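# Ergodic aperiodic random walks need not mix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the complete mixing problem in the negative. The connected Lie group $\mathrm{Aff}^+(\mathbb R)\times\mathbb R^2$ carries a finitely supported probability measure that is ergodic and strictly aperiodic but not mixing. We also solve the strong convergence problem for averages of unitary representations in the negative: a probability measure of full support can have an averaging operator whose powers do not converge strongly. For a probability-preserving action, this operator can even have infinite entropy.

## 1. Introduction

Let $\mu$ be a probability measure on a locally compact second countable group $G$, with convolution powers $\mu^n$. Let $L^1_0(G)$ be the space of integrable functions with integral zero for left Haar measure. The measure $\mu$ is:

- *adapted* if its support generates a dense subgroup;
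- *strictly aperiodic* if its support lies in no coset of a proper closed normal subgroup;
- *ergodic* if $\|\frac1n\sum_{k=1}^n\mu^k*f\|_1\to0$ for all $f\in L^1_0(G)$;
- *(completely) mixing* if $\|\mu^n*f\|_1\to0$ for all $f\in L^1_0(G)$.

Ergodicity is equivalent to the Liouville property: every $h\in L^\infty(G)$ with $h(x)=\int h(gx)\,d\mu(g)$ is constant [R]. Mixing implies ergodicity and strict aperiodicity.

**The complete mixing problem.** *Is every ergodic, strictly aperiodic measure mixing?*

The answer is yes for compact groups [KI], abelian groups [Fo], spread-out measures [Gl], and groups with small invariant neighbourhoods [J1]. Lin and Wittmann [LW] obtained weak mixing on nilpotent groups. The general problem is recorded as open in [GJR, §4]. Recently Bénard and Frisch [BF] settled a neighbouring question by classifying the connected Lie groups on which every adapted measure is ergodic.

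**Theorem A.** *There is a finitely supported probability measure $\mu$ on $G=\mathrm{Aff}^+(\mathbb R)\times\mathbb R^2$ such that:*

1. *its support lies in no coset of any proper closed subgroup;*
2. *$\mu$ is ergodic;*
3. *for every $\varepsilon>0$ there is a nonzero $f\in L^1_0(G)$ with $\|\mu^n*f\|_1\ge(1-\varepsilon)\|f\|_1$ for all $n$.*

**The strong convergence problem.** *Let $\mu$ be adapted and strictly aperiodic, and let $\pi$ be a continuous unitary representation. Do the powers of $P=\int\pi(g)\,d\mu(g)$ converge strongly?*

This goes back to the work of Derriennic and Lin [DL]. Weak convergence always holds [LW]. The best results I know on strong convergence are proved or surveyed by Jaworski [J2]. They cover spread-out measures, ergodic measures, and many classes of groups, including nilpotent groups, solvable Lie groups, connected algebraic groups, and groups with small invariant neighbourhoods.

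**Theorem B.** *There are a totally disconnected, locally compact, second countable group $G$, a probability measure $\mu$ with support $G$, a continuous unitary representation $\pi$, and an orthonormal sequence $(u_n)$ such that*
$$\sum_{n\ge0}\|Pu_n-u_{n+1}\|<\infty .$$
*In particular, $P^n$ does not converge strongly. Moreover, $G$ has an ergodic probability-preserving action for which the doubly stochastic operator $Tf(x)=\int f(g^{-1}x)\,d\mu(g)$ has infinite Downarowicz–Frej entropy.*

### The idea

Both problems are related to the operator version of Kushnirenko's theorem due to Frej and Huczek [FH]. For a doubly stochastic operator, they show that three properties are equivalent: the powers tend to zero on the almost weakly stable part of the space, all orbits are precompact, and all sequence entropies vanish. So once unimodular eigenvalues are excluded, convergence fails exactly when the iterates retain information. Aperiodicity excludes the eigenvalues, and both of our examples retain information.

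The operator in Theorem B resembles an example from [FH], a shift composed with convex combinations close to the identity. There the damping factors have product zero. Ours has small rotations in place of the averaging, so that the product is positive. Entropy is then detected with the subgraph partitions of [DF, FH].

In Theorem A the retained information is the starting point, which is visible only to an observer who knows the time. We use an affine iterated function system of similarity dimension exactly one. At time $n$ the walk acquires about $n^{-3/2}$ new near-coincidences with words of the same length, and about $n^{-1}$ with words of arbitrary length. The first series converges, which prevents mixing. The second diverges, which gives ergodicity. We prove these counts by averaging over the translation parts, following the transversality method of fractal geometry [PS, PSS].

## 2. The measures

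Write $G=\mathbb R\times\mathbb R^3$ with the product
$$(x,z)(x',z')=(x+e^{z_1}x',\,z+z').$$
The subgroup $G_0=\mathbb R\times\{0\}$ is normal, and $G/G_0=\mathbb R^3$.

Fix an integer $q\ge100$, large enough for Lemma 4. Choose a probability vector $(p_1,\dots,p_q)$ with
$$\frac1{2q}\le p_s\le\frac2q$$
and with $\log(p_2/p_1)$, $\log(p_3/p_1)$ rationally independent. Put $\alpha_s=(\log p_s,c_s)\in\mathbb R^3$. Here $c_4,\dots,c_7$ are $(1,0),(\sqrt2,0),(0,1),(0,\sqrt2)$, and all other $c_s$ vanish. The differences $\alpha_s-\alpha_1$ generate a dense subgroup of $\mathbb R^3$.

For a parameter $b\in\mathbb R^q$ define
$$g_s=(b_s,\alpha_s),\qquad \mu_b=\sum_s p_s\delta_{g_s}.$$
We prove (1) and (3) of Theorem A for almost every $b$, and (2) for a set of $b$ of positive Lebesgue measure.

**Lemma 1.** *Property (1) holds for all $b$ outside a hyperplane.*

*Proof.* We must show that the closed subgroup $H$ generated by the $g_1^{-1}g_s$ is $G$. For $s=2,3$, the affine part of $g_1^{-1}g_s$ is a nontrivial dilation with fixed point $(b_s-b_1)/(p_1-p_s)$. Outside a hyperplane these two points differ, so the commutator is a nontrivial element of $G_0$. Thus $H\cap G_0$ is a nonzero closed subgroup of $\mathbb R$ invariant under a nontrivial dilation. Hence $G_0\subset H$. Finally, $H/G_0$ is closed and dense in $\mathbb R^3$. ∎

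### Words and edges

For a word $w=w_1\dots w_n$ in the letters $1,\dots,q$, put
$$|w|=n,\qquad p_w=\prod_i p_{w_i},\qquad \alpha_w=\sum_i\alpha_{w_i},\qquad g_w=g_{w_1}\cdots g_{w_n}.$$
We call $p_w$ the *weight* of $w$. Infinite words have weight $0$. For a finite or infinite word, put
$$Y_w=\sum_i p_{w_1\dots w_{i-1}}e_{w_i}\in\mathbb R^q,$$
where $(e_s)$ is the standard basis. Then
$$Y_{uw}=Y_u+p_uY_w,\qquad |Y_w|\le2,\qquad |Y_w-e_{w_1}|\le4/q.$$
In particular, $1\le|Y_w-Y_v|\le2$ when $w_1\ne v_1$. Also
$$g_v^{-1}g_w=\big(p_v^{-1}\langle Y_w-Y_v,b\rangle,\ \alpha_w-\alpha_v\big).\tag{2.1}$$

A *random word* is an infinite word with independent letters of law $p$. Given a random word $\omega$, put $W_n=\omega_n\dots\omega_1$ and $L_n=g_{W_n}$. Then $L_n$ is the left random walk with step law $\mu_b$. Note that $W_m$ is a suffix of $W_n$ for $m\le n$.

A *box* is a set $O=I\times J\subset G$, where $I$ is a bounded open interval and $J=(-\tau,\tau)^3$. Put $|O|=|I||J|$. Define the set of *edges*
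$$\mathcal E_b(O)=\{(w,v):\ w,v\text{ nonempty finite words},\ w_1\ne v_1,\ g_v^{-1}g_w\in O\}.$$
The box is *thin* if $\tau\le1/2$. Every edge of a thin box satisfies $1/2\le p_w/p_v\le2$.

Throughout, $\varphi$ denotes a nonnegative function in $C_c(\mathbb R^q)$. For vectors $X,Z$ with norms in $[1,2]$ and intervals $I,I'$, Fubini's theorem gives
$$\int_{\langle X,b\rangle\in I}\varphi\,db\le C_\varphi|I|,\qquad
\int_{\langle X,b\rangle\in I,\ \langle Z,b\rangle\in I'}\varphi\,db\le C_\varphi\frac{|I||I'|}{|X\wedge Z|}.\tag{2.2}$$

### The abelian part

Let $S_n=\alpha_{W_n}$ and $\bar\alpha=\mathbb E S_1$. The first coordinate $\bar\alpha_1$ is negative. The steps of $S_n$ are bounded, and their law is carried by no coset of a proper closed subgroup. Stone's local limit theorem [St] therefore gives, for each fixed cube $J=(-\tau,\tau)^3$,
$$\mathbb P(S_k\in y+J)=k^{-3/2}\Big(|J|\,\gamma\Big(\frac{y-k\bar\alpha}{\sqrt k}\Big)+o(1)\Big)\tag{2.3}$$
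uniformly in $y$. Here $\gamma$ is a nondegenerate centred Gaussian density. In particular,
$$\sup_y\mathbb P(S_k\in y+J)\le C_J(1+k)^{-3/2}.\tag{2.4}$$
Let $U(B)=\sum_{k\ge0}\mathbb P(S_k\in B)$.

**Lemma 2.** *There are constants $c_0,C_0>0$, independent of $J$, with the following properties.*

*(a) We have $U(y+J)\le C_J/(1+|y_1|)$. Also $\limsup_{|y_1|\to\infty}|y_1|\,U(y+J)\le C_0|J|$, uniformly in $y_2,y_3$.*

*(b) For each fixed $y$, we have $\liminf_n n\,\mathbb E\,U(S_n+y+J)\ge c_0|J|$.*

*Proof.* (a) Put $x=y_1/\bar\alpha_1$, and split $S_k$ into two independent halves. If $S_k\in y+J$, the first coordinate of one half deviates from its mean by at least $(|\bar\alpha_1||k-x|-\tau)/2$. Apply Hoeffding's inequality to that half and (2.4) to the other. This gives
$$\mathbb P(S_k\in y+J)\le C_J(1+k)^{-3/2}e^{-c(k-x)^2/(1+k)}.$$
So $U(y+J)$ is bounded, and is exponentially small as $x\to-\infty$.

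Let $x\to+\infty$. The terms with $k\notin[x/2,2x]$ have exponentially small sum. The other terms with $|k-x|>R\sqrt x$ have sum at most $C_J\epsilon(R)/x$, where $\epsilon(R)\to0$ as $R\to\infty$. By (2.3) and the bound $\gamma(z)\le Ce^{-cz_1^2}$, the terms with $|k-x|\le R\sqrt x$ have sum at most $(C|J|+o(1))/x$, with $C$ independent of $J$ and $R$. Now let $R\to\infty$.

(b) Choose $R$ with $\mathbb P(|S_n-n\bar\alpha|\le R\sqrt n)\ge1/2$ for all $n$. On this event, for large $n$, each term of $U(S_n+y+J)$ with $|k-n|\le\sqrt n$ is at least $c|J|n^{-3/2}$ by (2.3). The constant $c$ does not depend on $J$ or $y$. ∎

Since $|w|\le|\log p_w|\le|w|\log(2q)$, part (a) gives, for finite words $w\neq\emptyset$ and $\bar v$,
$$\sum_{\substack{v\text{ begins with }\bar v\\ \alpha_w-\alpha_v\in J}}p_v
=p_{\bar v}\,U(\alpha_w-\alpha_{\bar v}+J)\le C_J\,p_{\bar v}\,\frac{1+|\bar v|}{|w|}.\tag{2.5}$$

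## 3. Failure of mixing

**Proposition 3.** *Property (3) holds for almost every $b$.*

*Proof.* Consider the random set
$$\Xi=\{g_v^{-1}g_{W_n}:\ n\ge0,\ |v|=n\}.$$
Cancelling the longest common prefix of $v$ and $W_n$ shows that, for every box $O=I\times J$,
$$\mathbb E\,\#(\Xi\cap O)\le1+\sum_{(w,v)\in\mathcal E_b(O),\ |w|=|v|}p_w .$$
By (2.1), (2.2) and (2.4), the integral of the last sum against $\varphi$ is at most
$$C\sum_{n\ge1}\ \sum_{|w|=|v|=n}p_wp_v\,\mathbf 1[\alpha_w-\alpha_v\in J]\le C\sum_{n\ge1}n^{-3/2}<\infty.$$
Exhaust $G$ and $\mathbb R^q$ using countably many boxes and test functions. We find that, for almost every $b$, the set $\Xi$ almost surely meets every compact set in a finite set.

Fix such a $b$, and take $t\in G$ outside the countable group generated by the $g_s$. Almost surely $t\notin\overline\Xi$. So there is a compact identity neighbourhood $V$ with
$$\mathbb P(\Xi\cap tVV^{-1}\ne\emptyset)<\varepsilon.$$
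Let $\phi$ be a probability density supported on $V$, and put $B_n=\bigcup_{|v|=n}g_vtV$. The density $\mu_b^n*\delta_t*\phi$ gives $B_n$ mass $1$. The density $\mu_b^n*\phi$ gives it mass less than $\varepsilon$, because $L_nV\cap B_n\neq\emptyset$ forces $\Xi\cap tVV^{-1}\ne\emptyset$.

Thus $f=\phi-\delta_t*\phi\in L^1_0(G)$ satisfies $\|f\|_1\le2$ and $\|\mu_b^n*f\|_1\ge2-2\varepsilon$ for all $n$. ∎

## 4. An angle estimate

To prove ergodicity we will use second moments, so we must integrate the factor $|X\wedge Z|^{-1}$ in (2.2). What matters in the next lemma is that the exponent exceeds $1$.

**Lemma 4.** *Suppose $q$ exceeds a suitable absolute constant. Let $u$ be any nonempty finite or infinite word, and let $\xi,\eta,\zeta$ be independent random words. Put*
$$X=Y_u+p_uY_\xi-Y_\eta,\qquad Z=Y_\xi-Y_\zeta.$$
*Then, for all $\delta>0$,*
$$\mathbb P\big(\eta_1\ne u_1,\ \zeta_1\ne\xi_1,\ |X\wedge Z|\le\delta\big)\le C_q\,\delta^{5/4}.$$

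*Proof.* All $O(\cdot)$ constants in this proof are absolute. We may assume that $\delta$ is small in terms of $q$. Condition on first letters with $\eta_1\ne u_1$ and $\zeta_1\neq\xi_1$. If $\{u_1,\eta_1\}\ne\{\xi_1,\zeta_1\}$, then $|X\wedge Z|\ge\sqrt3-O(1/q)>1$. So assume that both sets equal $\{a,a'\}$.

*Revealing the letters.* At step $i=1,2,\dots$, choose among $\xi,\eta,\zeta$ the word whose revealed prefix has the largest weight, breaking ties by a fixed rule. Call this weight $\kappa_i$, and reveal the next letter $s_i$ of that word. Given the past, $s_i$ has law $p$.

The sequence $\kappa_i$ is nonincreasing. In any four consecutive steps some word is chosen twice. Before step $i$, some word has been chosen at most $i/3$ times. Hence
$$\kappa_{i+3}\le(2/q)\kappa_i,\qquad \kappa_i\ge(2q)^{-1-i/3}.\tag{4.1}$$

Let $X^i,Z^i$ be the vectors computed from the prefixes revealed before step $i$. Then
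$$X-X^i=\sum_{j\ge i}\kappa_j\theta_je_{s_j},\qquad Z-Z^i=\sum_{j\ge i}\kappa_j\theta'_je_{s_j},$$
where each $(\theta_j,\theta_j')$ is $(p_u,1)$, $(-1,0)$ or $(0,-1)$. Put
$$V=X_aZ-Z_aX,\qquad V^i=X^i_aZ^i-Z^i_aX^i .$$
Then $|V|\le|X\wedge Z|$ and $|V-V^i|=O(\kappa_i)$.

Suppose that $s=s_i\notin\{a,a',s_{i+1},s_{i+2}\}$. We have
$$V_s-V^i_s=X_a(Z_s-Z_s^i)-Z_a(X_s-X_s^i)+(X_a-X^i_a)Z^i_s-(Z_a-Z^i_a)X^i_s .$$
Since $X^i_s,Z^i_s=O(1/q)$, (4.1) shows that this equals $\kappa_i(X_a\theta_i'-Z_a\theta_i)+O(\kappa_i/q)$. Also $|X_a|,|Z_a|=1+O(1/q)$ and $p_u\le2/q$. For large $q$ we conclude that
$$s_i\notin\{a,a',s_{i+1},s_{i+2}\}\quad\Longrightarrow\quad|V_{s_i}-V^i_{s_i}|\ge\kappa_i/2.\tag{4.2}$$

*Half of the letters are constrained.* Let $M$ be the largest integer with $(2q)^{-1-M/3}\ge4\delta$. On the event $|X\wedge Z|\le\delta$, for $i\le M$, we have $|V|\le\kappa_i/4$ and hence $|V^i|=O(\kappa_i)$. So at most $L$ coordinates of $V^i$ have modulus at least $\kappa_i/4$, where $L$ is an absolute integer.

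Let $B_i$ consist of $a,a'$, the letters $s_{i-1},s_{i-2}$ when defined, and the indices of the $L$ coordinates of $V^i$ of largest modulus, with ties broken by a fixed rule. This set is determined before step $i$. Call $i$ *constrained* if $s_i\in B_i$. Given the past, this has probability at most $2(L+4)/q$.

Suppose that $|X\wedge Z|\le\delta$ and that $i\le M$ is unconstrained. Then $|V_{s_i}-V^i_{s_i}|<\kappa_i/2$. By (4.2), the next occurrence of the letter $s_i$ is at step $i+1$ or $i+2$, and that step is constrained. The map sending a step to the next occurrence of its letter is injective. Therefore at least $M/2$ of the first $M+2$ steps are constrained.

For large $q$, the probability of this is at most
$$2^{M+2}\big(2(L+4)/q\big)^{M/2}\le4(2q)^{-5M/12}\le C_q\delta^{5/4}.\qquad∎$$

## 5. Counting edges

Using Euclidean measure on subspaces, define for linearly independent $X,Z$
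$$k_\varphi(X)=\frac1{|X|}\int_{X^\perp}\varphi,\qquad k_\varphi(X,Z)=\frac1{|X\wedge Z|}\int_{X^\perp\cap Z^\perp}\varphi.$$
These functions are continuous. With independent random words $\xi,\eta,\xi',\eta'$, put
$$\rho(\varphi)=\mathbb E\big[k_\varphi(Y_\xi-Y_\eta);\ \xi_1=1,\ \eta_1=2\big],$$
$$\sigma(\varphi)=\mathbb E\big[k_\varphi(Y_\xi-Y_\eta,\,Y_{\xi'}-Y_{\eta'});\ \xi_1\ne\eta_1,\ \xi_1'\ne\eta_1'\big].$$
Then $\rho$ is a nonzero Radon measure on $\mathbb R^q$. Lemma 4 with $u$ infinite shows that $\sigma$ is also a Radon measure.

For thin boxes $O_i=I_i\times J_i$, define a function of $b$ by
$$\Sigma_N(O_1,O_2)=\sum p_{uw}.$$
The sum is over quadruples $(u,w,v,v')$ of nonempty words with
$$|uw|\le N,\qquad (uw,v)\in\mathcal E_b(O_1),\qquad (w,v')\in\mathcal E_b(O_2).$$

**Lemma 5.** *We have*
$$\limsup_{N\to\infty}\frac1{\log^2N}\int\varphi\,\Sigma_N(O_1,O_2)\,db\le C_0^2\,|O_1||O_2|\,\sigma(\varphi).$$

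*Proof.* Constants $C$ in this proof may depend on the boxes and on $\varphi$.

For $1\le m<n$, let $\pi_{n,m}$ be the measure giving mass $p_up_wp_vp_{v'}$ to each quadruple of nonempty words with
$$|uw|=n,\quad|w|=m,\quad u_1\ne v_1,\quad w_1\ne v_1',\quad \alpha_{uw}-\alpha_v\in J_1,\quad\alpha_w-\alpha_{v'}\in J_2.$$
By (2.5), its total mass is at most $C/(nm)$. Put $X=Y_{uw}-Y_v$, $Z=Y_w-Y_{v'}$, and
$$K=\frac1{p_vp_{v'}}\int_{\langle X,b\rangle\in p_vI_1,\ \langle Z,b\rangle\in p_{v'}I_2}\varphi\,db .$$
By (2.1),
$$\int\varphi\,\Sigma_N\,db=\sum_{m<n\le N}\int K\,d\pi_{n,m}.\tag{5.1}$$
Let $\beta=|X\wedge Z|+p_w$. The two bounds in (2.2), together with $p_{v'}\ge p_w/2$, give $K\le C/\beta$.

*Small $\beta$.* Let $\delta\le1/4$. If $\beta\le\delta$, then $p_w\le\delta$ and $p_v,p_{v'}\le2\delta$. Let $\bar v,\bar v'$ be the shortest prefixes of $v,v'$ of weight at most $2\delta$. They are nonempty and have length at most $1+\log(1/\delta)$.

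Every triple $(\xi,\eta,\zeta)$ of infinite words beginning with $(w,\bar v,\bar v')$ belongs to the event of Lemma 4, with $C\delta$ in place of $\delta$. Distinct triples $(w,\bar v,\bar v')$ define disjoint cylinders. So, for each fixed $u$, the triples that arise satisfy $\sum p_wp_{\bar v}p_{\bar v'}\le C\delta^{5/4}$. Sum over the continuations of $\bar v,\bar v'$ using (2.5), and then over $u$. This gives
$$\pi_{n,m}(\beta\le\delta)\le\frac{C\delta^{5/4}\log^2(1/\delta)}{nm}.$$
Summing over dyadic ranges of $\beta$, we obtain
$$nm\int_{\beta\le\delta}K\,d\pi_{n,m}\le C\delta^{1/5}.\tag{5.2}$$
In particular, $nm\int K\,d\pi_{n,m}$ is bounded uniformly in $n$ and $m$.

*Large $\beta$.* Fix $\delta$, and let $m$ and $n-m$ tend to infinity. On $\{\beta>\delta\}$ we eventually have $|X\wedge Z|\ge\delta/2$. Since $p_v,p_{v'}\to0$, Fubini's theorem and uniform continuity of $\varphi$ give, uniformly on this set,
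$$K=|I_1||I_2|\,k_\varphi(X,Z)+o(1).$$
Let $\psi(X,Z)=k_\varphi(X,Z)\chi(|X\wedge Z|)$, where $0\le\chi\le1$ is continuous, vanishes on $[0,\delta/4]$, and equals $1$ on $[\delta/2,\infty)$.

Fix $j$. Eventually all four words have length at least $j$. Group the quadruples by their prefixes $\bar u,\bar w,\bar v,\bar v'$ of length $j$. Within a group, $(X,Z)$ is within $O(2^{-j})$ of $(Y_{\bar u}-Y_{\bar v},\,Y_{\bar w}-Y_{\bar v'})$. By the identity in (2.5) and Lemma 2(a), the group has mass at most
$$p_{\bar u}p_{\bar w}p_{\bar v}p_{\bar v'}\,\frac{C_0^2|J_1||J_2|+o(1)}{nm}.$$
Letting $j\to\infty$ and using uniform continuity of $\psi$, we get
$$\limsup\ nm\int\psi\,d\pi_{n,m}\le C_0^2|J_1||J_2|\,\sigma(\varphi).$$
Combine this with (5.2) and let $\delta\to0$:
$$\limsup_{m,\ n-m\to\infty}nm\int K\,d\pi_{n,m}\le C_0^2|O_1||O_2|\,\sigma(\varphi).$$
For fixed $R$, the terms of (5.1) with $m\le R$ or $n-m\le R$ contribute $O(\log N)$. Since $\sum_{m<n\le N}1/(nm)\le(1+\log N)^2$, the lemma follows. ∎

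Call a box $O=(t-r,t+r)\times(-\tau,\tau)^3$ *admissible* if $t,r,\tau$ are rational and $0<\tau\le r/(100(|t|+r))$. There are countably many admissible boxes. Every neighbourhood of a point of $G_0$ contains one. The group law gives
$$O^{-1}\subset O':=(-t-2r,-t+2r)\times(-\tau,\tau)^3,$$
$$OO^{-1}\cup O^{-1}O\subset O'':=(-3r,3r)\times(-2\tau,2\tau)^3.$$
All three boxes are thin, with $|O'|=2|O|$ and $|O''|=24|O|$.

For admissible $O$ and $N\ge2$, let
$$\mathcal F_N=\{(w,v)\in\mathcal E_b(O):\ w_1=1,\ v_1=2,\ |w|\le N\}.$$
These edges have $|v|\le2N$, since $p_v\ge p_w/2$. Count the edges met by the walk on either side:
$$D_N=\#\{(w,v)\in\mathcal F_N:w=W_{|w|}\},\qquad D'_N=\#\{(w,v)\in\mathcal F_N:v=W_{|v|}\}.$$
Define Borel functions of $b$ by
$$F_N^O=\frac{\mathbb E D_N}{|O|\log N},\qquad Q^O_N=\frac{\mathbb E [D_N^2]+\mathbb E [(D_N')^2]}{(|O|\log N)^2}.$$
Note that $(F_N^O)^2\le Q_N^O$.

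**Lemma 6.** *There is a constant $C_1$, independent of $O$ and $\varphi$, such that*
$$\liminf_N\int\varphi F^O_N\,db\ge c_0\,\rho(\varphi),\qquad\limsup_N\int\varphi\,Q^O_N\,db\le C_1\,\sigma(\varphi).$$

*Proof.* Write $O=I\times J$. We have
$$\int\varphi\,\mathbb E D_N\,db=\sum_{n\le N}\ \sum_{\substack{|w|=n,\ w_1=1,\ v_1=2\\ \alpha_w-\alpha_v\in J}}p_wp_v\cdot\Big(\frac1{p_v}\int_{\langle Y_w-Y_v,b\rangle\in p_vI}\varphi\,db\Big).$$
The factor in parentheses is bounded, so the total is $O(\log N)$ by (2.5). As $n\to\infty$, that factor equals $|I|k_\varphi(Y_w-Y_v)+o(1)$, uniformly.

Group the pairs by their prefixes $\bar w,\bar v$ of length $j$. By Lemma 2(b), the sum of $p_wp_v$ over a group is
$$p_{\bar w}p_{\bar v}\,\mathbb E\,U(S_{n-j}+\alpha_{\bar w}-\alpha_{\bar v}+J)\ge p_{\bar w}p_{\bar v}\,\frac{c_0|J|-o(1)}n.$$
Letting $j\to\infty$ shows that the $n$th inner sum is at least $(c_0|O|\rho(\varphi)-o(1))/n$. This proves the first assertion.

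Expand $\mathbb E[D_N^2]$ over ordered pairs of edges $(w,v),(w',v')\in\mathcal F_N$. There are three cases.

- Identical edges contribute $\mathbb E D_N$.
- If $w\ne w'$, the pair contributes only when one of $w,w'$ is a proper suffix of the other. It then contributes the weight of the longer word. The total is at most $2\Sigma_N(O,O)$.
- Suppose $w=w'$ and $v\ne v'$. Neither of $v,v'$ is a prefix of the other, since their weights differ by a factor at most $e^{2\tau}<2$. Both begin with $2$. So $v=u\tilde v$ and $v'=u\tilde v'$, with $u$ nonempty and $\tilde v_1\ne\tilde v_1'$. Then $(u\tilde v,w)\in\mathcal E_b(O')$ and $(\tilde v,\tilde v')\in\mathcal E_b(O'')$. As $p_w\le2p_v$, the total is at most $2\Sigma_{2N}(O',O'')$.

The same argument applies with the two sides exchanged. Hence
$$\mathbb E[D_N^2]\le\mathbb E D_N+2\Sigma_N(O,O)+2\Sigma_{2N}(O',O''),$$
$$\mathbb E[(D_N')^2]\le2\,\mathbb E D_N+2\Sigma_{2N}(O',O')+2\Sigma_N(O,O'').$$
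Lemma 5 now gives the second assertion, with $C_1=154\,C_0^2$. ∎

## 6. Ergodicity

A nonconstant harmonic function forces all edges of some box to lie on rare trajectories. This makes the second moment much larger than the square of the first.

**Lemma 7.** *If $\mu_b$ is not ergodic, then for every $\varepsilon>0$ there is an admissible box $O$ such that $F_N^O(b)^2\le\varepsilon\,Q_N^O(b)$ for all $N\ge2$.*

*Proof.* Take a nonconstant bounded real harmonic function and convolve it on the right with a suitable member of an approximate identity in $C_c(G)$. We obtain a nonconstant bounded function $h$ with
$$h(x)=\sum_sp_sh(g_sx)\ \text{ for all }x,\qquad \lim_{y\to e}\sup_x|h(xy)-h(x)|=0.$$
By the Choquet–Deny theorem [CD], bounded continuous harmonic functions of an adapted measure on an abelian group are constant. So $h$ does not factor through $G/G_0$. Choose $x,x'$ with $x'x^{-1}\in G_0$ and $h(x)\ne h(x')$.

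The bounded martingales $h(L_nx)$ and $h(L_nx')$ converge, and their limits have different means. For some $\kappa>0$, the limits therefore differ by more than $4\kappa$ with positive probability. Put
$$B_y=\Big\{\sup_n|h(L_ny)-h(y)|>\kappa\Big\},\qquad \Psi(y)=\mathbb P(B_y).$$
The Markov property and martingale convergence give $\mathbb E\Psi(L_kx)\to0$ and $\mathbb E\Psi(L_kx')\to0$. So for large $k$ there is a value of $L_k$ for which $y=L_kx$ and $y'=L_kx'$ satisfy
$$|h(y)-h(y')|>3\kappa,\qquad\Psi(y),\Psi(y')<\varepsilon/5 .$$

By normality, $y'y^{-1}\in G_0$. Choose an admissible box $O$ in such a small neighbourhood of $y'y^{-1}$ that
$$g_v^{-1}g_w\in O\quad\Longrightarrow\quad|h(g_wy)-h(g_vy')|<\kappa.$$
This is possible because $(g_vy')^{-1}g_wy\in y'^{-1}Oy$, which is then close to $e$.

Every edge $(w,v)\in\mathcal F_N$ now satisfies $|h(g_wy)-h(y)|>\kappa$ or $|h(g_vy')-h(y')|>\kappa$. Using $p_w\le2p_v$ and the Cauchy–Schwarz inequality, we get
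$$\mathbb E D_N=\sum_{\mathcal F_N}p_w\le\mathbb E[D_N;B_y]+2\,\mathbb E[D_N';B_{y'}]\le\sqrt{\varepsilon\big(\mathbb E[D_N^2]+\mathbb E[(D_N')^2]\big)}.\qquad∎$$

**Proof of Theorem A.** Fix an admissible box $O$. By Lemma 6, the sequence $F_N^O$ is bounded in $L^2$ on each compact set. Let $F$ be a weak subsequential limit in $L^2_{\rm loc}$. Then $c_0\rho\le F\,db$. So $\rho$ has a density $\rho'$, and $c_0\rho'\le F$ almost everywhere. Let $\sigma'$ be the density of the absolutely continuous part of $\sigma$. It is finite almost everywhere.

For $\varepsilon>0$, consider the Borel set
$$B=B(O,\varepsilon)=\{b:\ F_N^O(b)^2\le\varepsilon Q_N^O(b)\text{ for all }N\ge2\}.$$
Weak lower semicontinuity of the norm and Lemma 6 give
$$c_0^2\int_B\varphi\,(\rho')^2\,db\le\int_B\varphi F^2\,db\le\varepsilon\limsup_N\int\varphi\,Q_N^O\,db\le\varepsilon C_1\sigma(\varphi).$$
Since $\varphi$ is arbitrary,
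$$c_0^2(\rho')^2\le\varepsilon C_1\sigma'\quad\text{almost everywhere on }B(O,\varepsilon).$$

None of $c_0,C_1,\rho',\sigma'$ depends on $O$. Discard the exceptional null sets for all admissible $O$ and all $\varepsilon=1/k$, and also the null set where $\sigma'=\infty$. By Lemma 7, every remaining $b$ for which $\mu_b$ is not ergodic satisfies $\rho'(b)=0$.

Thus $\mu_b$ is ergodic for almost every $b$ in $\{\rho'>0\}$. This set has positive measure because $\rho\ne0$. Lemma 1 and Proposition 3 complete the proof. ∎

## 7. Proof of Theorem B

### Parameters

Let $\delta_j=\pi2^{-j}$ for $j\ge1$. Choose an integer $\ell_j$ so large that, for some $t_j\in(0,2^{-j-1}]$, the number
$$z_j=1-t_j+t_je^{i\delta_j}$$
has argument $\vartheta_j=\pi/(2\ell_j)$. Since $z_j$ lies on the chord from $1$ to $e^{i\delta_j}$, we have $|z_j|=\cos(\delta_j/2)/\cos(\delta_j/2-\vartheta_j)$. Hence
$$\ell_j(1-|z_j|)\le-\ell_j\log|z_j|\le\frac\pi2\tan\frac{\delta_j}2\le\delta_j.\tag{7.1}$$
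Put $N_0=0$ and $N_j=N_{j-1}+\ell_j$.

### The group

Let $\mathcal H$ be the real Hilbert space with orthonormal basis $e_{j,n}$, where $j\ge1$ and $n\in\mathbb Z/N_j$. The compact group $K=\prod_j\mathbb Z/N_j$ acts by shifting each block cyclically. Let $\theta=(1,1,\dots)\in K$, so that $\theta e_{j,n}=e_{j,n+1}$.

Let $\Lambda$ be the countable group of orthogonal matrices with real algebraic entries that differ from the identity in finitely many entries. The group $K$ normalizes $\Lambda$. Put $G=\Lambda K$. This is a linear variant of a permutation group used in [AGW].

Let $K_j\le K$ be the subgroup acting trivially on the first $j$ blocks. Every element of $G$ commutes with $K_j$ for large $j$. So the $K_j$ form a base of identity neighbourhoods for a group topology on $G$. In this topology $K$ is compact and open, and has countable index. Thus $G$ is totally disconnected, locally compact and second countable.

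The action on $\mathcal H$ is strongly continuous on $K$, hence on $G$. Let $\pi$ be its complexification. Since $\Lambda$ contains $\bigoplus_j\mathbb Z/N_j$, it is dense in $G$. So the coset $\theta\Lambda$ is also dense.

### The measure

For $N_{j-1}\le n<N_j$, let $\Pi_n$ be the plane spanned by $e_{j,n}$ and $e_{j+1,n}$. Identify it with $\mathbb C$ by sending these two vectors to $1$ and $i$. The planes $\Pi_n$, $n\ge0$, use disjoint pairs of basis vectors. So the vectors
$$u_n=e^{i(n-N_{j-1})\vartheta_j}\in\Pi_n$$
are orthonormal in $\mathcal H$.

Let $R_j\in\Lambda$ rotate each plane $\Pi_n$ with $N_{j-1}\le n<N_j$ by the angle $\delta_j$, and fix their orthogonal complement. The operator $(1-\sum_k t_k)I+\sum_k t_kR_k$ acts on each of these planes as multiplication by $z_j$. Therefore $P_0=\theta\big((1-\sum_k t_k)I+\sum_k t_kR_k\big)$ satisfies
$$P_0u_n=|z_j|\,u_{n+1}\qquad(N_{j-1}\le n<N_j).$$
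This includes the case $n=N_j-1$, because $\ell_j\vartheta_j=\pi/2$ and $u_{N_j}=e_{j+1,N_j}$.

Enumerate $\Lambda=\{\lambda_1,\lambda_2,\dots\}$. Choose $m_k\ge1$ such that $\lambda_ku_n=u_n$ for all $n\ge m_k$, and put $\epsilon_k=2^{-k-1}/m_k$. Define
$$\mu=\Big(1-\sum_jt_j-\sum_k\epsilon_k\Big)\delta_\theta+\sum_jt_j\delta_{\theta R_j}+\sum_k\epsilon_k\delta_{\theta\lambda_k}.$$
This probability measure charges every point of $\theta\Lambda$, so it has full support. Its averaging operator is $P=P_0+\sum_k\epsilon_k\theta(\lambda_k-I)$. By (7.1),
$$\sum_n\|Pu_n-u_{n+1}\|\le\sum_j\delta_j+2\sum_k\epsilon_km_k<\infty.$$

Put $d_k=\sum_{n\ge k}\|Pu_n-u_{n+1}\|$, so that $d_k\to0$. Since $P$ is a contraction,
$$\|P^nu_k-u_{k+n}\|\le d_k\qquad\text{for all }n.\tag{7.2}$$
For large $k$, the vectors $P^nu_k$, $n\ge0$, are at mutual distance at least $\sqrt2-2d_k>1$. So they do not converge.

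### Infinite entropy

We recall the definition from [DF, FH]. For $f:\Omega\to[0,1]$, let $A_f=\{(x,t):t\le f(x)\}\subset\Omega\times[0,1]$. For a finite collection $\mathcal C$ of such functions, let $\mathcal A(\mathcal C)$ be the partition generated by the sets $A_f$. Then
$$h(T)=\sup_{\mathcal C}\lim_{N\to\infty}\frac1NH\Big(\bigvee_{n<N}\mathcal A(T^n\mathcal C)\Big).$$
The set $A_f\triangle A_{f'}$ has measure $\|f-f'\|_1$.

Let $\Omega$ be the product of standard Gaussian lines indexed by the basis of $\mathcal H$. The matrices in $G$ have finitely many nonzero entries in each row and column. They act on $\Omega$ and preserve its measure. The action is ergodic by the Hewitt–Savage law, since $\Lambda$ contains all finitary permutations.

Fix $r$, and let $\chi_1,\dots,\chi_r$ be the indicators of a partition of $\mathbb R$ into intervals of equal Gaussian measure. Put
$$f_{i,n}(x)=\chi_i(\langle u_n,x\rangle),\qquad \mathcal C_n=(f_{1,n},\dots,f_{r,n}).$$
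The partitions $\mathcal A(\mathcal C_n)$ are independent, and each has entropy $\log r$.

If $g$ has law $\mu^n$, then $T^nf_{i,k}(x)=\mathbb E\,\chi_i(\langle gu_k,x\rangle)$. By (7.2),
$$\mathbb E\|gu_k-u_{k+n}\|^2=2-2\langle P^nu_k,u_{k+n}\rangle\le2d_k.$$
For unit vectors $v,v'$, the distance $\|\chi_i(\langle v,\cdot\rangle)-\chi_i(\langle v',\cdot\rangle)\|_1$ is at most $1$, depends only on $\|v-v'\|$, and tends to zero with it. Hence
$$\sup_n\|T^nf_{i,k}-f_{i,k+n}\|_1\to0\qquad(k\to\infty).$$
By continuity of conditional entropy for partitions of bounded size, we can fix $k$ such that
$$H\big(\mathcal A(\mathcal C_{k+n})\mid\mathcal A(T^n\mathcal C_k)\big)\le1\qquad\text{for all }n.$$
It follows that
$$N\log r=H\Big(\bigvee_{n<N}\mathcal A(\mathcal C_{k+n})\Big)\le H\Big(\bigvee_{n<N}\mathcal A(T^n\mathcal C_k)\Big)+N.$$
So $h(T)\ge\log r-1$ for every $r$, and $h(T)=\infty$. ∎

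**Remark.** The measures in Theorem A come from a parameter set of positive measure, and we do not exhibit an explicit parameter. The group in Theorem B is not compactly generated, so that theorem does not decide strong convergence for compactly generated groups.
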